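# Standard coalescents beyond the additive kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard additive coalescent describes the last stages of a system of $n$ equal masses in which $x$ and $y$ merge at rate $x+y$. Its known constructions rest on exact formulas. We prove that a standard coalescent exists and is unique for an open set of kernels of degree one, which contains $(x^p+y^p)^{1/p}$ for every $1\le p<\infty$. After a time shift $\beta^{-1}\log n$, where $\beta$ depends on the kernel, the finite system converges to an eternal process. Up to translation in time, this is the only eternal coalescent whose largest mass is $o(e^t)$ as $t\to-\infty$. The proof uses a coupling which brings two coalescents polynomially closer than the size of their fluctuations.

## 1 Introduction

**Merging masses.** Let $\mathcal S$ be the set of nonincreasing nonnegative sequences $\mathbf x=(x_1,x_2,\dots)$ with sum $1$, equipped with the $\ell^1$ distance. In the $K$-coalescent, or Marcus–Lushnikov process, every pair of masses $x,y$ merges into $x+y$ at rate $K(x,y)$. A $K$-coalescent indexed by $\mathbb R$ is called *eternal*. A basic question is whether the process started from $n$ equal masses has a limit when it is observed at the times where its masses become macroscopic. Such a limit is called a *standard* coalescent.

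**The additive kernel.** For $K(x,y)=x+y$, Evans & Pitman [11] proved convergence after the time shift $\frac12\log n$. Aldous & Pitman [4] obtained the limit by cutting the Brownian tree, and later classified all eternal additive coalescents [5]. Bertoin [6] obtained it from a Brownian excursion with drift. Kortchemski & Thévenin [17] coupled these two representations through the cut-tree. All these results use identities which are special to the kernel $x+y$.

**Other kernels.** Aldous [1, 2] raised the problem of standard coalescents for general homogeneous kernels. To our knowledge, convergence and uniqueness have been established only in exactly solvable cases, namely the constant, additive and multiplicative [3] ones. The closest result is due to Fournier [12], who constructed a coalescent issued from dust when $K\asymp x^\lambda+y^\lambda$ with $0<\lambda<1$.

Comparisons with the mean-field equation of Smoluchowski [19, 10, 9] hold over a fixed time horizon, long before macroscopic masses appear. The long-time behaviour of that equation is known for solvable kernels [18] and near the constant kernel [8]. In degree one, self-similar solutions with heavy tails are constructed in [7], and [16] gives evidence of oscillations for kernels concentrated near the diagonal.

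**The standard $K$-coalescent.** Let $\mathcal K$ be the set of continuous symmetric functions $K:[0,\infty)^2\to[0,\infty)$ which are homogeneous of degree one, are $C^2$ on $(0,\infty)^2$, and satisfy
$$K(1,0)=1,\qquad K_x\ge0,\qquad |K|_*:=\sup\big(|K_x|+x|K_{xx}|\big)<\infty .$$
Subscripts denote partial derivatives, and $\mathcal K$ carries the distance $|K-K'|_*$. We call $K\in\mathcal K$ a *norm kernel* if $K_x>0$ and $K_{xx}\ge0$ on $(0,\infty)^2$. Examples are $(x^p+y^p)^{1/p}$ for $1\le p<\infty$, and their finite convex combinations. Set $M_p(\mathbf x)=\sum_i x_i^p$.

**Theorem 1.1.** *There is an open subset of $\mathcal K$, containing every norm kernel, with the following property. For every $K$ in it, there exist $\beta\ge3/2$ and an eternal $K$-coalescent $X^K$ such that:*

*(i) If $X^n$ is the $K$-coalescent started from $n$ masses $1/n$, then*
$$\big(X^n(t+\beta^{-1}\log n)\big)_{t\in\mathbb R}\ \xrightarrow[n\to\infty]{(d)}\ X^K\qquad\text{in }\mathbb D(\mathbb R,\mathcal S).$$
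*The same limit is obtained from any initial states $\mathbf x^n$ such that $M_2(\mathbf x^n)\to0$ and $\sup_nM_p(\mathbf x^n)/M_2(\mathbf x^n)^{p-1}<\infty$ for every $p\ge3$, with deterministic shifts $-\beta^{-1}\log M_2(\mathbf x^n)+O(1)$. Almost surely, as $t\to-\infty$, we have $e^{-t}X^K_1(t)\to0$, and $e^{-\beta t}M_2(X^K(t))$ tends to a positive constant.*

*(ii) Conversely, let $X$ be an eternal $K$-coalescent such that $e^{-t}X_1(t)\to0$ almost surely as $t\to-\infty$. Then $X$ has the law of $X^K(\cdot+S)$, for some real random variable $S$ independent of $X^K$.*

*For the additive kernel $\beta=2$, and for every other norm kernel $3/2<\beta<2$.*

Processes are extended as constants before their starting time. The theorem shows that the standard additive coalescent persists under small perturbations of the kernel, but norm kernels need not be close to $x+y$. The exponent $\beta$ is not determined by the degree of homogeneity. The hypothesis in (ii) cannot be dropped: the nonstandard additive coalescents of [5] have a largest mass of exact order $e^t$.

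The idea of the proof is as follows. At a very negative time $t$, a typical mass is of order $s=e^{\beta t}$. A discrepancy between two coalescents can grow at a rate close to $1$, so we need to bring them within distance roughly $o(e^{t})=o(s^{1/\beta})$. Independent copies are expected to differ by $s^{1/2}$, which is too large when $\beta\le2$.

We therefore couple the mergers of masses with the same ranks. When the distance is $d$, the difference is then driven by a noise of variance about $d^{1/\beta}$ instead of $1$. The stability of the mean-field equation suggests the balance $d^2\approx s\,d^{1/\beta}$, that is, $d\approx s^{\beta/(2\beta-1)}$. This is small enough because $\beta^2/(2\beta-1)\ge 9/8>1$.

Several tools are adapted from earlier work. The $L^1$ distance between tail functions comes from Fournier & Laurençot [13]. Couplings in $\ell^1$ were used to construct infinite coalescents in [14]. The contraction argument of Section 3.2 is a variant of Harris' theorem in the form given by Hairer & Mattingly [15].

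**Perspectives.** We do not treat $\max(x,y)$, which is not smooth, or the shear kernel $(x^{1/3}+y^{1/3})^3$. Nor do we classify the eternal coalescents with masses of order $e^t$. We expect that the $\ell^2$ condition on their weights in [5] should be replaced by an $\ell^{\beta/(\beta-1)}$ condition.

**Overview of the paper.** Section 2 collects a priori estimates, and Section 3 studies the linearized mean-field equation. Section 4 constructs the coupling and proves Theorem 1.1 (i). Part (ii) is proved in Section 5.

## 2 The coalescent and Smoluchowski's equation

### 2.1 Definitions

Fix a norm kernel $K^\circ$ and take $K\in\mathcal K$ with $|K-K^\circ|_*<\varepsilon_0$. The number $\varepsilon_0\le1/10$ is chosen in Section 3.2 and depends only on $K^\circ$. The open set of the theorem is the union of these balls. The letters $C,k,\gamma$ denote positive constants which may change from line to line. In Section 2, they depend on the kernel only through $K^\circ$.

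The function $K^\circ_x(\cdot,y)$ increases to $\lim_{x\to\infty} K^\circ(x,y)/x=1$. Hence, with $\Lambda=11/10$,
$$0\le K_x\le\Lambda,\qquad xK_{xx}\ge-\varepsilon_0,\qquad \max(x,y)\le K(x,y)\le x+\Lambda y. \tag{2.1}$$
Euler's relation $xK_{xx}+yK_{xy}=0$ and symmetry give
$$x|K_{xx}|\le C\min(1,y/x),\qquad |K_{xy}|\le C/\max(x,y). \tag{2.2}$$
An element of $\mathcal S$ is *finite* if it has finitely many nonzero terms.

**Lemma 2.1.** *Two $K$-coalescents with finite initial states can be coupled so that $e^{-\Lambda t}\|X(t)-X'(t)\|_1$ is a supermartingale.*

*Proof.* In the state $(\mathbf x,\mathbf x')$, set $\delta_i=x_i-x_i'$, $y_i=\min(x_i,x_i')$ and $d=\sum|\delta_i|$. Merge $i$ and $j$ in both systems at rate $K(y_i,y_j)$. This does not increase $d$.

The remaining rate in $X$ can be written $a_{ij}+a_{ji}$ with $0\le a_{ij}\le\Lambda\delta_i^+$. View $a_{ij}$ as the rate at which mass $j$ moves onto mass $i$. Then $j$ moves at total rate at most $\Lambda d/2$, and the same holds in $X'$. Make the moves of $j$ simultaneous as often as possible, so that $j$ moves in at least one system at rate at most $\Lambda d/2$. Each such event increases $d$ by at most $x_j+x_j'-|\delta_j|=2y_j$. Reordering does not increase $d$, so the drift of $d$ is at most $\Lambda d$. ∎

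By approximation, the $K$-coalescent extends to a càdlàg Feller process on $\mathcal S$. This is the process meant in Theorem 1.1.

We identify $\mathbf x$ with $\sum_{x_i>0}\delta_{x_i}$. For a measure $c$ on $(0,\infty)$ with $\int x\,c(dx)=1$, set
$$M_p=\int x^pc(dx),\qquad s=M_3^{1/2},\qquad U_p=M_p/s^{p-1},$$
$$G_c(z)=\int_{(0,z]}y\,c(dy),\qquad \Gamma_c(z)=\int\min(y,z)\,c(dy)=z\int_z^\infty G_c(y)\frac{dy}{y^2}.$$
Observe that $M_2\le s$ and $G_c\le\Gamma_c$. Given $A=(A_p)_{p\ge4}$, let $\mathcal R(A)$ be the set of such measures with $U_p\le A_p$ for every integer $p\ge4$. Constants may depend on $A$ unless stated otherwise.

Write $\Delta\varphi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$ and
$$\langle\varphi,Q(\mu,\nu)\rangle=\tfrac12\iint K\,\Delta\varphi\,d\mu\,d\nu .$$
Smoluchowski's equation is $\dot c_t=Q(c_t,c_t)$. Since $K\le\Lambda(x+y)$, every finite measure with a finite second moment generates a unique global solution, which conserves mass [19, Theorem 2.1]. A *solution* always starts from a finite measure in some $\mathcal R(A)$, and $s_t$ stands for $s(c_t)$. The drift of a finite coalescent $X$ is $Q(X,X)+R(X)$, where
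$$R(\mathbf x)=-\tfrac12\sum_iK(x_i,x_i)(\delta_{2x_i}-2\delta_{x_i}).$$

Define dilations by $\langle\varphi,c^{(\lambda)}\rangle=\lambda^{-1}\langle\varphi(\lambda\,\cdot),c\rangle$. They map solutions to solutions, preserve $U_p$ and multiply $s$ by $\lambda$. We set $\hat c=c^{(1/s(c))}$.

### 2.2 A priori bounds

We have $\dot M_3=\frac32\iint K\,xy(x+y)\,dc\,dc$, and $x^2+y^2\le K(x,y)(x+y)\le\Lambda(x+y)^2$. Therefore
$$3/2\le\dot s_t/s_t\le4. \tag{2.3}$$
For $x\ge y$ and integer $p\ge4$, we have $K\Delta(x^p)\le px^py+C_px^{p-1}y^2$. It follows that
$$\dot M_p\le pM_p+C_pM_2M_{p-1}. \tag{2.4}$$
The drift of $M_p(X)$ satisfies the same bound. By the usual truncation argument, all moments of a solution stay finite.

Combining (2.3) and (2.4) gives $\dot U_p\le-U_p/2+C_pU_{p-1}$, with $U_3=1$. Thus solutions issued from $\mathcal R(A)$ stay in some $\mathcal R(A')$. Moreover, after a time depending only on $A$, the quantities $U_4$ and $U_5$ are bounded by an absolute constant.

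If $U_4\le B$, Hölder's inequality gives $k_0=k_0(B)>0$ such that
$$1-G_c(s/2)\ge k_0. \tag{2.5}$$
In particular, $M_2\ge k_0s/2$.

**Lemma 2.2.** *Suppose that $U_4(c_t)\le B$ for all $t$. The following bounds hold with constants depending only on $B$, and on $R$ in (b).*

*(a) $\Gamma_{c_t}(\varepsilon s_t)\le C(\varepsilon^{1/4}+e^{-t})$ for all $\varepsilon>0$.*

*(b) For every $R\ge1$ there is $R'$ such that $c_t([Rs_t,R's_t])\ge k/s_t$ for $t\ge1$.*

*Proof.* (a) Fix $z$ and write $G=G_{c_t}(z)$. Mergers of a mass at most $z$ with a mass larger than $z$ give
$$\dot G\le-G(1-G). \tag{2.6}$$
So $e^tG/(1-G)$ is nonincreasing. For $z=\varepsilon s_t$ with $\varepsilon<1/2$, let $r$ be the time when $s_r=2z$, or $r=0$ if $s_0>2z$. By (2.5), $G_{c_t}(z)\le e^{-(t-r)}/k_0$, and by (2.3) this is at most $C(\varepsilon^{1/4}+e^{-t})$. Integration gives the bound on $\Gamma$.

(b) Set $z=s_{t-1}/2$ and $g_j(r)=1-G_{c_r}(jz)$, so that $g_0=1$. On $[t-1,t]$, the inequality $K(x,y)\ge y$ and (2.5) give $\dot g_{j+1}\ge k_0(g_j-g_{j+1})$. Hence $g_j(t)\ge\mathbb P(\mathrm{Poisson}(k_0)\ge j)$. The mass above $Rs_t$ is thus bounded below, while the mass above $R's_t$ is at most $R'^{-2}$. ∎

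### 2.3 Two distances

Given a scale $s>0$, put $\xi=x/s$ and
$$h(x)=1+a\xi^3,\qquad \omega(x)=(1+\xi^2)/s .$$
The parameter $a\in(0,1]$ is provided by Lemma 2.4 below. Different values of $a$ give equivalent norms. For a signed measure $\mu$, set $H_\mu(x)=\mu((x,\infty))$ and $D_\mu(x)=\int_x^\infty H_\mu$, and define
$$W(\mu)=\int_0^\infty|H_\mu|\,h,\qquad Z(\mu)=\int_0^\infty|D_\mu|\,\omega,\qquad \|\chi\|=\sup|\chi|/\omega .$$
An index $t$ on these quantities means that $s=s_t$.

Test functions vanish at $0$, so that $\langle\psi,\mu\rangle=\int\psi'H_\mu$. If $\langle x,\mu\rangle=0$, then $D_\mu(0)=0$ and $\langle\psi,\mu\rangle=\int\psi''D_\mu$. In that case,
$$Z(\mu)=\sup_{\|\psi''\|\le1}\langle\psi,\mu\rangle\le CW(\mu).$$
For $\mathbf x,\mathbf x'\in\mathcal S$, we have $\|\mathbf x-\mathbf x'\|_1=\int|H_{\mathbf x-\mathbf x'}|\le W(\mathbf x-\mathbf x')$. Finally, since $H_c$ is monotone, for $\lambda\in[1/2,2]$,
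$$W(c^{(\lambda)}-c)\le C|\lambda-1|\,W(c). \tag{2.7}$$

**Lemma 2.3.** *We have $|\langle\psi,Q(\mu,\nu)\rangle|\le C\|\psi''\|\,W(\mu)W(\nu)$.*

*Proof.* The function $K\Delta\psi$ vanishes on the axes, so the left side is $\frac12|\iint\partial_x\partial_y(K\Delta\psi)H_\mu(x)H_\nu(y)\,dx\,dy|$. By (2.1) and (2.2),
$$|\partial_x\partial_y(K\Delta\psi)|\le C\|\psi''\|(x+y)\,\omega(x+y)\le C\|\psi''\|h(x)h(y).\qquad∎$$

The next estimate says that $W$ grows slowly, up to a term controlled by the weaker norm $Z$. We use a smoothed absolute value:
$$f_b(z)=z^2/(2b)\ \text{ if }|z|\le b,\qquad f_b(z)=|z|-b/2\ \text{ otherwise}.$$
It is convex, with $|f_b'|\le1$ and $f_b''\le1/b$. Both $|z|-f_b(z)$ and $b|\partial_bf_b(z)|$ lie in $[0,\min(b,|z|)]$.

**Lemma 2.4.** *For every $B$ there is $a=a(B)$ with the following property. Let $s$ depend on $t$, with $\dot s\ge3s/2$. Let $Y,Y'$ be finite measures of mass $M_1=1$ such that $\bar c=(Y+Y')/2$ has finite moments and $M_4(\bar c)\le Bs^3$. Set $\mu=Y-Y'$, $H=H_\mu$ and $\varphi(x)=\int_0^xf_b'(H)h$. Then, for $\varepsilon\in(0,1)$,*
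$$\int f_b(H)\,\partial_th+\langle\varphi,Q(Y,Y)-Q(Y',Y')\rangle\le\big(\tfrac1{10}+C\Gamma_{\bar c}(\varepsilon s)\big)W(\mu)+C_\varepsilon Z(\mu)+2\int\min(b,|H|)\,h .$$

*Proof.* Since $Q(Y,Y)-Q(Y',Y')=2Q(\bar c,\mu)$, the bracket equals $\int H\,(\mathcal T\varphi'+g)$, where
$$\mathcal T\chi(x)=\int K(x,y)\big(\chi(x+y)-\chi(x)\big)\bar c(dy),\qquad g(x)=\int K_x\,\Delta\varphi\ \bar c(dy).$$

Set $\ell=Hf_b'(H)-f_b(H)\ge0$. By convexity, $H(x)f_b'(H(x+y))\le f_b(H(x))+\ell(x+y)$, with equality for $y=0$. Consequently
$$\int H\,\mathcal T\varphi'\le\int f_b(H)\,\mathcal Th+\int\mathcal T(\ell h).$$
The last integral is nonpositive, because $K(x-y,y)\le K(x,y)$.

Using (2.1) and $|\Delta\varphi|\le y(h(x+y)+h(y))$, we find
$$(\partial_t+\mathcal T)h\le\rho:=a\big(-\tfrac32\xi^3+C(1+\xi^2)\big),\qquad |g|\le2\Lambda+a\big(\Lambda\xi^3+C(1+\xi^2)\big).$$
Choose $a$ so that $\rho\le1/10$, and then $R$ so that $\rho+|g|\le0$ for $\xi\ge R$. Let $\vartheta$ be a cutoff which is $1$ for $\xi\le R$, is $0$ for $\xi\ge2R$, and is affine in between. Then
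$$\int f_b(H)\rho+\int H(1-\vartheta)g\le\tfrac1{10}W(\mu)+2\int\min(b,|H|)h .$$

It remains to treat $\vartheta g$. The masses $y\le\varepsilon s$ contribute at most $C\Gamma_{\bar c}(\varepsilon s)$ to it in absolute value. Let $g_1$ be the contribution of the masses $y>\varepsilon s$. We have $|\Delta\varphi|\le2xh(x+y)$, so (2.2) gives $|\partial_x(K_x\Delta\varphi)|\le Ch(x+y)$. Hence $|g_1'|\le C_\varepsilon/s$, and $\int Hg_1=\int D_\mu\, g_1'\le C_\varepsilon Z(\mu)$. ∎

Letting $b\to0$ and using Gronwall's lemma, we obtain that any two solutions issued from $\mathcal R(A)$ with the same $s_0$ satisfy
$$W_t(c_t-c_t')\le C_t\,W_0(c_0-c_0'). \tag{2.8}$$

## 3 The linearized equation has a spectral gap

We now show that the only perturbation of a solution which survives is a change of scale. The convexity of $K^\circ$ makes the linearized equation almost positivity preserving at the level of second derivatives.

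### 3.1 The backward equation

Fix a solution $c$ and set $\mathcal L_t\psi(x)=\int K\Delta\psi\,c_t(dy)$. If $\psi''=\chi$, then $(\mathcal L_t\psi)''=(\mathcal T_t+\mathcal B_t)\chi$. Here $\mathcal T_t$ is the operator $\mathcal T$ above with $\bar c=c_t$, and
$$\mathcal B_t\chi(x)=\int\Big(2K_x\int_x^{x+y}\chi+K_{xx}\int_0^x\!\!\int_0^y\chi(u+v)\,dv\,du\Big)c_t(dy).$$
Let $|\mathcal B_t|$ be the operator obtained by replacing $K_{xx}$ with $|K_{xx}|$. From (2.1) and (2.2),
$$\mathcal T_t\xi^2\le2\xi^2+C(1+\xi),\qquad|\mathcal B_t|1\le C,\qquad|\mathcal B_t|\xi^2\le2\Lambda\xi^2+C(1+\xi). \tag{3.1}$$
Thus $\mathcal T_t$ generates a non-explosive jump process $\Xi$, and $\mathcal B_t$ is bounded for $\|\cdot\|_t$. The Dyson series defines operators $P_{r,t}$ such that $\chi_r=P_{r,t}\chi$ solves
$$-\partial_r\chi_r=(\mathcal T_r+\mathcal B_r)\chi_r,\qquad\chi_t=\chi,$$
and $\|P_{r,t}\chi\|_r\le e^{C(t-r)}\|\chi\|_t$. Integrating twice in $x$ gives $\psi_r$ with $\psi_r''=\chi_r$, $-\partial_r\psi_r=\mathcal L_r\psi_r$ and $\psi_t=\psi$.

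Suppose that $\mu=Y-Y'$ satisfies $d\mu_u=(Q(Y_u,Y_u)-Q(Y'_u,Y'_u))\,du+dE_u$. Since $\langle\mathcal L_u\psi,\mu\rangle=2\langle\psi,Q(c_u,\mu)\rangle$, we get
$$\langle\psi,\mu_t\rangle=\langle\psi_r,\mu_r\rangle+\int_r^t\langle\psi_u,Q(Y_u+Y_u'-2c_u,\mu_u)\rangle\,du+\int_r^t\langle\psi_u,dE_u\rangle. \tag{3.2}$$

Set $v_t(x)=xH_{c_t}(x)\le1$ and
$$m_t(\chi)=\int v_t\chi=\langle x\psi'-\psi,c_t\rangle .$$
Apply (3.2) to $Y=c^{(\lambda)}$ and $Y'=c$. By (2.7) and Lemma 2.3, the quadratic term is $O((\lambda-1)^2)$. Differentiating at $\lambda=1$ gives the conservation law
$$m_r(P_{r,t}\chi)=m_t(\chi). \tag{3.3}$$

### 3.2 Contraction of the backward equation

**Proposition 3.1.** *If $\varepsilon_0$ is small enough, then for all $0\le r\le t$,*
$$\|P_{r,t}\chi\|_r\le C\big(|m_t(\chi)|+e^{-\gamma(t-r)}\|\chi\|_t\big).$$

*Proof.* We first consider a window $[r,t]$ of length $T$, with $r$ larger than a constant depending on $A$ and $K^\circ$. By Section 2.2, the constants in Steps 1 to 3 then depend only on $K^\circ$.

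Let $\mathcal B^+$ and $P^+$ be defined with $K_{xx}^+$ in place of $K_{xx}$. These operators are positive. We write $\mathrm{err}$ for any term bounded by $C_T\varepsilon_0\|\chi\|_t$. By (2.1), $\|(P_{u,t}-P^+_{u,t})\chi\|_u=\mathrm{err}$ for $u\in[r,t]$. Hence $P^+$ satisfies (3.3) up to $\mathrm{err}$, and
$$m_r(|P_{r,t}\chi|)\le m_t(|\chi|)+\mathrm{err}. \tag{3.4}$$

*Step 1: an upper bound.* In Steps 1 to 3 we use the equivalent weight $\omega=(1+\alpha\xi^2)/s$. By (2.3) and (3.1), for small $\alpha$,
$$s(\partial_t+\mathcal T)\omega\le-\tfrac32+\alpha\big(-\tfrac52\xi^2+C(1+\xi)\big)\le-1-2.4\,\alpha\xi^2 .$$
Since $2\Lambda=2.2$, there is $R$ such that $(\partial_t+\mathcal T+\mathcal B^+)\omega\le-\omega/10$ for $\xi\ge R$.

Write $\mathcal B^+=\mathcal B^0+\mathcal B^1$, where $\mathcal B^1$ retains only $x\le Rs$, $y>\varepsilon s$, and values of $\chi$ on $[\varepsilon^2s,s/\varepsilon]$. For $x\le Rs$, the three discarded parts give
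$$\mathcal B^0\omega\le C\big(\Gamma_{c_t}(\varepsilon s)+\varepsilon+\varepsilon U_4\big)\omega .$$
By Lemma 2.2 (a), this is at most $\omega/2$ if $\varepsilon$ is small and $r$ is large. So $(\partial_t+\mathcal T+\mathcal B^0)\omega\le-\omega/10$ everywhere.

The kernel of $\mathcal B^1$ is bounded by $C/s$, and $v_t\ge k$ on $[\varepsilon^2s,s/\varepsilon]$ by Lemma 2.2 (b). Hence $\mathcal B^1\chi\le Cm_t(\chi)\,\omega$ for $\chi\ge0$. Duhamel's formula now gives, with $C_1$ independent of $T$,
$$\|P^+_{u,t}|\chi|\,\|_u\le e^{-(t-u)/10}\|\chi\|_t+C_1m_t(|\chi|)+\mathrm{err},\qquad u\in[r,t]. \tag{3.5}$$

*Step 2: cancellation.* We claim that, for $T$ large enough, there is $k_1\in(0,1)$ such that, when $\varepsilon_0$ is small, the conditions $m_t(\chi)=0$ and $\|\chi\|_t\le4C_1m_t(|\chi|)$ imply
$$m_r(|P_{r,t}\chi|)\le(1-k_1)\,m_t(|\chi|)+\mathrm{err}. \tag{3.6}$$
Normalize the positive and negative parts of $\chi$ by $m_t(\chi^\pm)=1$, and set $\chi_u^\pm=P^+_{u,t}\chi^\pm$. For small $\varepsilon_0$, we have $m_u(\chi_u^\pm)\ge3/4$ and $\|\chi_u^\pm\|_u\le9C_1+1$.

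The integral of $v_u\omega$ outside $[\eta s_u,s_u/\eta]$ is at most $C\eta$, because $v_u\le1$ and $U_5$ is bounded. Thus, for some $\eta>0$ independent of $T$,
$$\int_{\eta s_u}^{s_u/\eta}\chi_u^\pm\ge\tfrac12 .$$
Keep only the masses $y\in[s_u/\eta,R's_u]$ in the first term of $\mathcal B^+$. Lemma 2.2 (b) and the positivity of $K_x^\circ$ give, for small $\varepsilon_0$,
$$\mathcal B_u^+\chi_u^\pm(z)\ge k_T/s_r\qquad\text{for }s_r/4\le z\le\eta s_u .$$

Start $\Xi$ at time $r$ from $x\in[s_r/4,s_r/2]$. When it is at $z$, jumps larger than $z/10$ have total rate at most $12$, and the other jumps produce a drift at most $1.11z$. As $s$ grows at rate at least $3/2$, Markov's inequality yields $\mathbb P(\Xi_u\le\eta s_u)\ge e^{-12T}/2$ for $u\in[t-1,t]$, provided $T$ is large. Therefore
$$\chi_r^\pm(x)\ge\int_{t-1}^t\mathbb E\big[\mathcal B_u^+\chi_u^\pm(\Xi_u)\big]du\ge k_T/s_r .$$
Since $v_r\ge k$ on $[s_r/4,s_r/2]$, we get $m_r(\min(\chi_r^+,\chi_r^-))\ge k_T$. This proves (3.6).

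*Step 3: contraction.* Fix $T$ as above, with also $e^{-T/10}\le1/4$. Set $\kappa=k_1/(2C_1)$ and $N_t(\chi)=m_t(|\chi|)+\kappa\|\chi\|_t$. Suppose that $m_t(\chi)=0$. If $\|\chi\|_t\le4C_1m_t(|\chi|)$, then (3.5) and (3.6) give
$$N_r(P_{r,t}\chi)\le(1-k_1/2)\,m_t(|\chi|)+\tfrac14\kappa\|\chi\|_t+\mathrm{err}.$$
Otherwise, (3.4) and (3.5) give
$$N_r(P_{r,t}\chi)\le m_t(|\chi|)+\tfrac12\kappa\|\chi\|_t+\mathrm{err}\le(1-k_1/2)\,m_t(|\chi|)+\tfrac34\kappa\|\chi\|_t+\mathrm{err}.$$
We now fix $\varepsilon_0$ so small that $N$ is strictly contracted in both cases.

*Step 4: conclusion.* The condition $m(\chi)=0$ is preserved by (3.3). We iterate Step 3 and use the bound $e^{C(t-r)}$ on the remaining intervals, whose lengths are bounded. This proves the proposition when $m_t(\chi)=0$.

The constant function $e_t=2/M_2(c_t)$ satisfies $m_t(e_t)=1$ and $\|e_t\|_t\le C$. For $0\le u'-u\le1$, the function $P_{u,u'}e_{u'}-e_u$ has bounded norm and is annihilated by $m_u$. Summing a geometric series gives $\|P_{r,t}e_t\|_r\le C$. It remains to write $\chi=m_t(\chi)e_t+(\chi-m_t(\chi)e_t)$. ∎

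### 3.3 The exponent $\beta$

**Proposition 3.2.** *There is $\beta\ge3/2$ such that, for all solutions $c,c'$ issued from $\mathcal R(A)$,*
$$W(\hat c_t-\hat c'_{t'})\le Ce^{-\gamma\min(t,t')},\qquad\Big|\log\frac{s_t}{\sigma(c_0)e^{\beta t}}\Big|\le Ce^{-\gamma t}.$$
*Here $W$ is taken at scale $1$, and $\sigma(c_0)>0$ satisfies $\sigma(c_0^{(\lambda)})=\lambda\sigma(c_0)$. Moreover, $\beta$ satisfies the last assertion of Theorem 1.1.*

*Proof.* We may assume that $s_0=s'_0=1$. Let $c^\lambda$ be the solution issued from $(1-\lambda)c_0+\lambda c_0'\in\mathcal R(A)$, and let $P,m,s$ refer to it. By (3.2), (2.8) and Lemma 2.3,
$$\partial_\lambda\langle\psi,c_t^\lambda\rangle=\int D_{c_0'-c_0}\,P_{0,t}\psi''.$$
Take $\varphi$ with $|\varphi''|\le1+x^2$. Put $\psi=s_t\varphi(\cdot/s_t)$ and $\tilde\psi=\psi-m_t(\psi'')x^3/(2s_t^2)$. The chain rule gives
$$\partial_\lambda\langle\varphi,\hat c_t^\lambda\rangle=\int D_{c_0'-c_0}\,P_{0,t}\tilde\psi''.$$
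Since $m_t(6x)=2s_t^2$, we have $m_t(\tilde\psi'')=0$, and also $\|\tilde\psi''\|_t\le C$. Proposition 3.1 therefore yields $Z(\hat c_t-\hat c_t')\le Ce^{-\gamma t}$.

To pass from $Z$ to $W$, let $\mu=\hat c_t-\hat c_t'$ and compare $H_\mu(x)$ with $(D_\mu(x)-D_\mu(x+\varepsilon))/\varepsilon$. This gives
$$\int|H_\mu|\le2Z(\mu)/\varepsilon+\Gamma_{\hat c_t}(\varepsilon)+\Gamma_{\hat c_t'}(\varepsilon).$$
The Cauchy–Schwarz inequality and the bound on $U_7$ give $W(\mu)\le C(\int|H_\mu|)^{1/2}$. By Lemma 2.2 (a), with $\varepsilon=e^{-\gamma t/2}$, we get the first estimate for $t=t'$. The general case follows by restarting one solution at time $|t-t'|$.

By Lemma 2.3, the quantity $\dot s_t/s_t=\frac12\langle x^3,Q(\hat c_t,\hat c_t)\rangle$ converges exponentially fast to a limit $\beta$ which does not depend on $c_0$. Integrating gives the second estimate.

Finally, let $K$ be a norm kernel. If $K=x+y$, then $\dot M_2=2M_2$, so $\beta=2$ by (2.5). Otherwise, convexity and strict monotonicity give $\max(x,y)<K<x+y$ on $(0,\infty)^2$. Lemma 2.2 (b) then gives $\dot M_3\ge(3+k)M_3$ and $\dot M_2\le(2-k)M_2$ for $t\ge1$. Hence $3/2<\beta<2$. ∎

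## 4 Coupling two coalescents

### 4.1 The rank coupling

In the *rank coupling* of two finite coalescents, the masses of ranks $i<j$ merge in both systems at rate $\min(K(x_i,x_j),K(x_i',x_j'))$. They merge in only one system at the remaining rate. Merging with a zero mass has no effect.

We consider a pair $(Y,Y')$ of one of two kinds: a finite coalescent together with a solution, or two finite coalescents under the rank coupling. Set $\mu=Y-Y'$. Let $q$ be the sum, over the possible transitions, of the rate times the squared $L^2(dx)$ norm of the jump of $H_\mu$.

**Lemma 4.1.** *For the first kind, $q\le3$. For the second kind, in the state $(\mathbf x,\mathbf x')$ and with $d=\|\mathbf x-\mathbf x'\|_1$,*
$$q\le C\big(d+\Gamma_{\mathbf x}(x_1d)\big).$$

*Proof.* Merging $x$ and $y$ changes $H$ by $J_{x,y}=\mathbb 1_{[0,x+y)}-\mathbb 1_{[0,x)}-\mathbb 1_{[0,y)}$. We have $\int J_{x,y}^2=\int|J_{x,y}|=2\min(x,y)$. For the first kind, $q\le\sum_{i<j}6x_ix_j\le3$.

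For the second kind, put $\delta_i=|x_i-x_i'|$. Mergers in only one system contribute at most
$$C\sum_{i<j}(\delta_i+\delta_j)(x_j+x_j')\le Cd,$$
where we used $j(x_j+x_j')\le2$. A simultaneous merger of $i<j$ has rate at most $3x_i$. Its jump is bounded by $2$ and has $L^1$ norm at most $2\min(\delta_i+\delta_j,\,x_j+x_j')$. These mergers therefore contribute at most
$$C\sum_{i,j}x_i\big(\delta_j+\min(\delta_i,x_j)\big)=C\Big(d+\sum_ix_i\Gamma_{\mathbf x}(\delta_i)\Big).$$
As $\Gamma_{\mathbf x}$ is concave and nondecreasing, Jensen's inequality concludes the proof. ∎

We now fix a reference solution $c$ issued from $\mathcal R(A)$. We take $a=a(B)$ in the definition of $W$, where $B$ is twice a uniform bound on $U_4(c_t)$. The following estimate is the core of the proof.

**Proposition 4.2.** *Let $\theta\in[1/3,3/4]$ and $\iota\in(0,1/50)$. There are $\delta,C>0$ with the following property. Start $(Y,Y')$ from a deterministic state at time $t_0\ge0$, and let $t\ge t_0$ satisfy $s_t^\iota\le\delta$. Let $\tau\ge t_0$ be a stopping time such that, for $t_0\le u<\tau\wedge t$:*

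*(a) $W_u(Y_u-c_u)\le\delta$ and $W_u(Y'_u-c_u)\le\delta$;*

*(b) all masses in the coalescents are at most $2s_u^{1-\iota}$;*

*(c) $q_u\le s_u^{\theta-1+9\iota}\big(s_u^\theta+W_u(\mu_u)\big)$.*

*Then*
$$\mathbb E\,W_{t\wedge\tau}(\mu_{t\wedge\tau})\le C\big(e^{(t-t_0)/4}\,W_{t_0}(\mu_{t_0})+s_t^\theta\big).$$

*Proof.* We may assume that $\tau>t_0$. Write $w(u)=\mathbb EW_{u\wedge\tau}(\mu_{u\wedge\tau})$ and $z(u)=\mathbb EZ_{u\wedge\tau}(\mu_{u\wedge\tau})$. The constants $C$ below do not depend on $\delta$. Decompose
$$d\mu=(Q(Y,Y)-Q(Y',Y'))\,du+R_u\,du+dN_u,$$
where $N$ is a martingale and $R_u$ collects the terms $R(\cdot)$. Up to time $\tau$, the jumps of $H_\mu$ are supported in $[0,4s^{1-\iota}]$, where $h\le Cs^{-3\iota}$. Before $\tau$, we also have $W_u(R_u)\le Cs_u^{1-4\iota}\le Cs_u^\theta$.

*Step 1: the strong norm.* Set $b_u=s_u^{\theta-1+4\iota}$ and $V_u=\int f_{b_u}(H_{\mu_u})h$. Up to time $\tau$, condition (b) and the moment bounds on $c$ give
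$$\int\min(b_u,|H_{\mu_u}|)\,h\le Cs_u^\theta .$$
In particular, $V_u\le W_u(\mu_u)\le V_u+Cs_u^\theta$, and the variation of $b_u$ contributes at most $Cs_u^\theta$ to the drift of $V$.

For a jump $J$, we have $f_b(H+J)-f_b(H)\le f_b'(H)J+J^2/(2b)$. By (c), the second-order terms contribute at most
$$Cs^{-3\iota}q/b\le Cs^{2\iota}(s^\theta+W).$$
The first-order terms are controlled by Lemma 2.4. It applies because (a) gives $M_4(\bar c)\le Bs^3$ for small $\delta$. Condition (a) and Lemma 2.2 also give $\Gamma_{\bar c}(\varepsilon s_u)\le C(\varepsilon^{1/4}+e^{-u})+\delta$. Fixing $\varepsilon$ small enough, we obtain
$$w(t)\le w(t_0)+Cs_t^\theta+\int_{t_0}^t\big(\tfrac19+C\delta+Ce^{-u}\big)w(u)\,du+C\int_{t_0}^tz(u)\,du. \tag{4.1}$$

*Step 2: the weak norm.* We apply (3.2) pathwise on $[t_0,t\wedge\tau]$, with $\|\psi''\|_{t\wedge\tau}\le1$. Proposition 3.1 gives $\|\psi_u''\|_u\le C$. By Lemma 2.3 and (a), the quadratic term is at most $C\delta\int W_u(\mu_u)\,du$. The terms $R_u$ contribute at most $Cs_t^\theta$.

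For the martingale term, cut time into intervals $I=[r,r']$ of length at most $1$, and stop $N$ at $\tau$. For $r''=r'\wedge\tau\ge r$, integration by parts gives
$$\int_r^{r''}\langle\psi_u,dN_u\rangle=\langle\psi_{r''},N_{r''}-N_r\rangle+\int_r^{r''}\langle\mathcal L_u\psi_u,N_u-N_r\rangle\,du .$$
By Lemma 2.3, this is at most $C\sup_{u\in I}W_r(N_u-N_r)$, uniformly in $\psi$.

Apply Doob's inequality to $H_N(x)$ for each $x$, then the Cauchy–Schwarz inequality in $x$, and finally (c):
$$\mathbb E\sup_{u\in I}W_r(N_u-N_r)\le Cs_r^{-3\iota}\Big(s_r^{1-\iota}\,\mathbb E\!\int_Iq_u\mathbb 1_{u<\tau}\,du\Big)^{1/2}\le Cs_r^{\iota}\Big(s_r^\theta+\int_Iw\Big).$$
Summing over intervals of length $1$, and possibly one shorter interval, yields
$$z(t)\le Cw(t_0)+Cs_t^\theta+C\delta\int_{t_0}^tw(u)\,du. \tag{4.2}$$

*Step 3: conclusion.* Both (4.1) and (4.2) hold at all earlier times as well. Put $\phi(u)=e^{(u-t_0)/4}w(t_0)+s_u^\theta$. Since $\dot\phi\ge\phi/4$, we have $\int_{t_0}^u\phi\le4\phi(u)$. Inserting (4.2) in (4.1), the finite quantity $\rho(t)=\sup_{u\le t}w(u)/\phi(u)$ satisfies
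$$\rho(t)\le C+\big(\tfrac49+C\delta\big)\rho(t)+C\int_{t_0}^te^{-u}\rho(u)\,du .$$
For small $\delta$, Gronwall's lemma gives $\rho\le C$. ∎

### 4.2 The coalescent follows the mean-field solution

Let the coalescent $X$ and the solution $c$ start from the same finite $\mathbf x\in\mathcal S\cap\mathcal R(A)$. Given $\iota\in(0,1/50)$, define
$$\tau_{\mathbf x}=\inf\big\{t\ge0:\ W_t(X(t)-c_t)>s_t^{1/4}\ \text{ or }\ X_1(t)>s_t^{1-\iota}\big\}.$$

**Proposition 4.3.** *We have $\mathbb P(\tau_{\mathbf x}\le t)\le Cs_t^{1/12}$. Moreover, for $\eta\in(0,1/2)$, $z>0$ and $s_t\le(\eta/2)^4$,*
$$\mathbb E\big[\Gamma_{X(t)}(z);\,t<\tau_{\mathbf x}\big]\le C_\eta\big((z/s_t)^{(1-\eta)/\beta}+e^{-t/2}\big). \tag{4.3}$$

*Proof.* Write $\tau=\tau_{\mathbf x}$. For the first bound we may assume that $s_t$ is small. Proposition 4.2 applies to $(X,c)$ with $\theta=1/3$, since $q\le3$. The initial discrepancy is zero, so
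$$\mathbb EW_{t\wedge\tau}\big(X(t\wedge\tau)-c_{t\wedge\tau}\big)\le Cs_t^{1/3}.$$
Hence the first condition causes an exit during $[t-1,t]$ with probability at most $Cs_t^{1/12}$.

Next set $V_p(u)=M_p(X(u))/s_u^{p-1}$. Before $\tau$, both $V_2$ and $V_3$ are bounded. By (2.3) and (2.4), the drift of $V_p$ is then at most $-V_p/2+C_pV_{p-1}$ for $p\ge4$. Induction on $p$ gives
$$\mathbb E\big[e^{(t\wedge\tau)/2}V_p(t\wedge\tau)\big]\le C_pe^{t/2}.$$
An exit due to the second condition forces $V_p(\tau)\ge s_\tau^{1-\iota p}$. Taking $p\ge2/\iota$, such an exit occurs during $[t-1,t]$ with probability at most $Cs_t$. Summing over unit intervals proves the first assertion.

For (4.3), use Lemma 2.2 to choose $\varepsilon$ and $t_1$ such that $\Gamma_{c_r}(\varepsilon s_r)\le\eta/2$ for $r\ge t_1$. We may assume that $t\ge t_1$. For $y\le\varepsilon s_t$, let $r$ be the first time in $[t_1,t]$ at which $\varepsilon s_r\ge y$. On $\{r<\tau\}$ we have $G_{X(r)}(y)\le\eta$.

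The process $G_{X(u)}(y)$ is nonincreasing, and its drift satisfies (2.6). Using Proposition 3.2,
$$\mathbb E\big[G_{X(t)}(y);\,t<\tau\big]\le e^{-(1-\eta)(t-r)}\le C_\eta\big((y/s_t)^{(1-\eta)/\beta}+e^{-t/2}\big).$$
The last bound is trivial for $y>\varepsilon s_t$. Integrating against $z\,y^{-2}dy$ on $[z,\infty)$ gives (4.3). ∎

### 4.3 Proof of Theorem 1.1 (i)

Since $\beta\ge3/2$, we have $\beta^2/(2\beta-1)\ge9/8>\Lambda$. We can thus choose $\theta$, and then $\eta\in(0,1/2)$ and $\iota\in(0,1/50)$, such that
$$\max(1/2,\Lambda/\beta)<\theta<\frac{\beta}{2\beta-1}\le\frac34,\qquad\frac{(1-\eta)\theta}{\beta}\ge2\theta-1+12\iota. \tag{4.4}$$

Let $\sigma_1=\sigma(\delta_1)$. For finite $\mathbf x$, set
$$t(\mathbf x)=\beta^{-1}\log\big(\sigma_1/\sigma(\mathbf x)\big).$$
For $n$ equal masses, this is $\beta^{-1}\log n$. On $\mathcal R(A)$ it is $-\beta^{-1}\log M_2(\mathbf x)+O(1)$. The moment assumption of the theorem places the initial states in some $\mathcal R(A)$.

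Take two sequences $\mathbf x^n,\mathbf x'^n$ of finite states in $\mathcal R(A)$ whose scales tend to $0$. Let $X,X'$ be the corresponding coalescents and $c,c'$ the corresponding solutions. Shift time by $t(\mathbf x^n)$ for $X$ and $c$, and by $t(\mathbf x'^n)$ for $X'$ and $c'$. Proposition 3.2 and (2.7) show that, locally uniformly in the new time $u$, as $n\to\infty$,
$$s_u\to\sigma_1e^{\beta u},\qquad s_u'\to\sigma_1e^{\beta u},\qquad W_u(c_u-c_u')\to0. \tag{4.5}$$

Fix $T>L$, with $L$ large. Run $X$ and $X'$ independently until time $-T$, under the rank coupling on $[-T,-L]$, and under the coupling of Lemma 2.1 afterwards. Let $\tau$ be the first time $u\ge-T$ at which one of the exit times of Proposition 4.3 has occurred, or at which
$$\Gamma_{X(u)}(s_u^{1+\theta})>s_u^{2\theta-1+11\iota}.$$

For fixed $z$, the process $\Gamma_{X(u)}(z)$ is nonincreasing. We can therefore bound the probability of this last event on each unit interval by applying (4.3) at its left endpoint. The term $e^{-t/2}$ in (4.3) tends to $0$ as $n\to\infty$, since $t$ there is the unshifted time. By (4.4) and the first part of Proposition 4.3,
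$$\limsup_n\mathbb P(\tau\le-L)\le Ce^{-\gamma L}, \tag{4.6}$$
with constants independent of $T$.

We check the assumptions of Proposition 4.2 before $\tau\wedge(-L)$, for large $n$. Conditions (a) and (b) follow from (4.5). For (c), Lemma 4.1 and the concavity of $\Gamma$ give
$$q\le C\Big(d+\Gamma_X(s^{1+\theta})\big(1+s^{-\theta-\iota}d\big)\Big)\le C\Big(d+s^{\theta-1+10\iota}(s^\theta+d)\Big).$$
This implies (c) when $L$ is large, because $d\le W$ and $\theta+9\iota<1$.

On $\{\tau>-T\}$, the discrepancy in $W$ at time $-T$ is at most $Ce^{-\beta T/4}+o(1)$. Proposition 4.2 yields
$$\limsup_n\mathbb E\big[\|X(-L)-X'(-L)\|_1;\,\tau>-L\big]\le Ce^{(1-\beta)T/4}+Ce^{-\beta\theta L}.$$
Choose $T$ so large that the first term is smaller than the second. By Lemma 2.1, the maximal inequality and (4.6), for all $u_*,\varepsilon>0$,
$$\limsup_n\mathbb P\Big(\sup_{-L\le u\le u_*}\|X(u)-X'(u)\|_1>\varepsilon\Big)\le Ce^{-\gamma L}+C\varepsilon^{-1}e^{\Lambda u_*}e^{-(\beta\theta-\Lambda)L}.$$
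The right side tends to $0$ as $L\to\infty$, by (4.4).

As the two sequences were arbitrary, the laws of the shifted processes are Cauchy for the Prokhorov distance associated with a complete Skorokhod metric on $\mathbb D(\mathbb R,\mathcal S)$. They converge to a limit $X^K$ which does not depend on the sequence. By the Feller property, $X^K$ is an eternal $K$-coalescent.

If $\mathbf x$ is not finite, let $\tilde{\mathbf x}$ be its first renormalized truncation within distance $s(\mathbf x)^3$, and set $t(\mathbf x)=t(\tilde{\mathbf x})$. For $\mathbf x\in\mathcal R(A)$ with small scale, $\tilde{\mathbf x}$ belongs to a fixed $\mathcal R(A')$ and $s(\tilde{\mathbf x})\sim s(\mathbf x)$. Since $e^{\Lambda t(\mathbf x)}s(\mathbf x)^3\to0$, Lemma 2.1 gives the same limit.

It remains to describe $X^K$ near $-\infty$. By Proposition 3.2, $M_2(\hat c_t)$ has a limit $m_*>0$ which does not depend on $c_0$. Passing to the limit in Proposition 4.3, we find that with probability at least $1-Ce^{-\gamma L}$, for every $u<-L$,
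$$X_1^K(u)\le Ce^{\beta(1-\iota)u},\qquad\big|e^{-\beta u}M_2(X^K(u))-m_*\sigma_1\big|\le Ce^{\beta u/4}.$$
Since $\beta(1-\iota)>1$, letting $L\to\infty$ completes the proof. ∎

## 5 Recovering the standard coalescent from an eternal one

Let $X$ be an eternal $K$-coalescent such that $e^{-t}X_1(t)\to0$ almost surely as $t\to-\infty$. We first show that this condition on a single mass forces all the moment bounds required in part (i).

### 5.1 From the largest mass to all moments

**Lemma 5.1.** *For every integer $p\ge4$, the variables $U_p(X(t))$ are tight as $t\to-\infty$.*

*Proof.* Let $\mathcal G$ be the generator. For a smooth function of finitely many moments, the sum defining $\mathcal G$ converges, is continuous on $\mathcal S$, and is bounded where $M_3$ is bounded below. Dynkin's formula for such functions thus extends from finite states by Lemma 2.1.

Merging $i$ and $j$ increases $M_3$ by $\Delta_{ij}=3x_ix_j(x_i+x_j)$. By (2.1),
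$$\sum_{i<j}K(x_i,x_j)\Delta_{ij}\ge3(M_3-M_4)\ge3M_3(1-M_3^{1/3}),$$
$$\sum_{i<j}K(x_i,x_j)\Delta_{ij}^2\le CM_5M_2\le CM_3^{13/6}.$$
Taylor's formula gives, for $\alpha>0$,
$$\mathcal GM_3^{-\alpha}\le\big(-3\alpha+C_\alpha M_3^{1/6}\big)M_3^{-\alpha}. \tag{5.1}$$
Set $\Theta=U_p^{-1/(p-3)}\le1$. Hölder's inequality gives $U_{p-1}\le\Theta U_p$, so (2.4) becomes
$$\mathcal GM_p\le(p+C\Theta)M_p. \tag{5.2}$$
At each merger $M_p$ increases and $M_3^{-\alpha}$ decreases, so the cross term in the product rule is nonpositive. With $\alpha=(p-1)/2$, we obtain
$$\mathcal GU_p\le\big(-\tfrac12+C\Theta+CM_3^{1/6}\big)U_p .$$
Hence there are $\varepsilon,B>0$ such that, on $\{M_3\le\varepsilon\}$,
$$\mathcal GU_p\le-U_p/4+C,\qquad\text{and}\qquad\mathcal GU_p\le-U_p/4\ \text{ if }U_p\ge B. \tag{5.3}$$

*Step 1: the remote past has no influence on $M_p$.* Write $M_p(u)$ for $M_p(X(u))$. Since $M_3\le X_1^2$, the integral $\int_{-\infty}^0M_3^{1/6}$ is almost surely finite. By (5.1), conditionally on $X(r)$, the process
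$$e^{3u}M_3(u)^{-1}\exp\Big(-C\int_r^uM_3^{1/6}\Big),\qquad u\ge r,$$
is a supermartingale. Comparing its values at $r$ and $0$ shows that $e^{-3r}M_3(r)$ is tight as $r\to-\infty$. As $M_p\le X_1^{p-3}M_3$, it follows that
$$e^{-pr}M_p(r)\to0\quad\text{in probability}. \tag{5.4}$$

*Step 2: $U_p$ comes down.* Let $T_r$ be the first time after $r$ at which $U_p\le B$ or $M_3\ge\varepsilon$. Before $T_r$, the second part of (5.3) and the convexity of $u\mapsto u^{-1/(p-3)}$ give $\mathcal G\Theta\ge k\Theta$. Since $\Theta\le1$, we get $\mathbb E\int_r^{T_r}\Theta\le1/k$.

By (5.2), the ratio
$$\frac{e^{-pt}M_p(t)\exp\big(-C\int_r^t\Theta\big)}{e^{-pr}M_p(r)}$$
has mean at most $1$. Together with (5.4), this shows that $M_p(t)\mathbb 1_{T_r>t}\to0$ in probability as $r\to-\infty$, for fixed $t$. Since $M_p(t)>0$, we conclude that $\mathbb P(T_r>t)\to0$.

*Step 3: $U_p$ stays down.* On $\{T_r\le t,\ M_3(t)<\varepsilon\}$ we have $U_p(X(T_r))\le B$. Apply the first part of (5.3) to $e^{u/4}U_p$, from time $T_r$ until $M_3$ reaches $\varepsilon$. This gives
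$$\mathbb E\big[U_p(X(t));\ T_r\le t,\ M_3(t)<\varepsilon\big]\le B+4C .$$
Let $r\to-\infty$. As $\mathbb P(M_3(t)<\varepsilon)\to1$ when $t\to-\infty$, the lemma follows. ∎

### 5.2 Proof of Theorem 1.1 (ii)

Set $S_n=n-t(X(-n))$ and $X^{[n]}=X(\cdot-S_n)$. By Lemma 5.1, for every $\varepsilon>0$ there is $A$ such that $\mathbb P(X(-n)\in\mathcal R(A))\ge1-\varepsilon$ for all $n$. Moreover, $s(X(-n))\to0$ almost surely.

The convergence in (i) holds along every sequence in $\mathcal R(A)$ whose scale tends to $0$, so it is uniform on $\mathcal R(A)$. By the Markov property, the conditional law of $X^{[n]}$ given $X(-n)$ converges in probability to the law of $X^K$. In particular, $X^{[n]}$ converges in distribution to $X^K$ and is asymptotically independent of $S_n$.

We check that $(S_n)$ is tight, using the fact that $M_2$ is nondecreasing in time. On $\{S_n<-L\}$, we have $M_2(X(0))\le M_2(X^{[n]}(-L))$. The left side is a fixed positive random variable. The right side tends to $0$ in probability as $n\to\infty$ and then $L\to\infty$.

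On $\{S_n>L\}$, we have $M_2(X^{[n]}(0))\le M_2(X(-L))$. The left side stays away from $0$ in probability, and the right side tends to $0$ as $L\to\infty$. Hence $(S_n)$ is tight.

Along a subsequence, $(X^{[n]},S_n)$ thus converges in distribution to a pair $(X^K,S)$ with independent coordinates. Time translation is jointly continuous on $\mathbb D(\mathbb R,\mathcal S)\times\mathbb R$, and $X=X^{[n]}(\cdot+S_n)$ for every $n$. Therefore $X$ has the law of $X^K(\cdot+S)$. ∎

## References

[1] D. Aldous. Stochastic coalescence. *Doc. Math.*, Extra Vol. ICM III (1998), 205–211.

[2] D. Aldous. Deterministic and stochastic models for coalescence (aggregation and coagulation): a review of the mean-field theory for probabilists. *Bernoulli* 5 (1999), 3–48.

[3] D. Aldous. Brownian excursions, critical random graphs and the multiplicative coalescent. *Ann. Probab.* 25 (1997), 812–854.

[4] D. Aldous and J. Pitman. The standard additive coalescent. *Ann. Probab.* 26 (1998), 1703–1726.

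[5] D. Aldous and J. Pitman. Inhomogeneous continuum random trees and the entrance boundary of the additive coalescent. *Probab. Theory Related Fields* 118 (2000).

[6] J. Bertoin. A fragmentation process connected to Brownian motion. *Probab. Theory Related Fields* 117 (2000).

[7] M. Bonacini, B. Niethammer and J. J. L. Velázquez. Self-similar solutions to coagulation equations with time-dependent tails: the case of homogeneity one. arXiv:1612.06610.

[8] J. A. Cañizo and S. Throm. The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel. *J. Differential Equations* 270 (2021).

[9] R. Catellier and S. Baudelet-Aponte Garcia. Convergence rate of observables in the Marcus–Lushnikov process toward Smoluchowski with singular homogeneous kernels. arXiv:2611.18380.

[10] E. Cepeda and N. Fournier. Smoluchowski's equation: rate of convergence of the Marcus–Lushnikov process. arXiv:1010.0598.

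[11] S. N. Evans and J. Pitman. Construction of Markovian coalescents. *Ann. Inst. H. Poincaré Probab. Statist.* 34 (1998).

[12] N. Fournier. Standard stochastic coalescence with sum kernels. *Electron. Commun. Probab.* 11 (2006), 141–148.

[13] N. Fournier and Ph. Laurençot. Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels. *J. Funct. Anal.* 233 (2006).

[14] N. Fournier and E. Löcherbach. Stochastic coalescence with homogeneous-like interaction rates. *Stochastic Process. Appl.* 119 (2009).

[15] M. Hairer and J. C. Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. In *Seminar on Stochastic Analysis, Random Fields and Applications VI*, Birkhäuser, 2011.

[16] M. Herrmann, B. Niethammer and J. J. L. Velázquez. Instabilities and oscillations in coagulation equations with kernels of homogeneity one. arXiv:1606.09405.

[17] I. Kortchemski and P. Thévenin. Coupling Bertoin's and Aldous–Pitman's representations of the additive coalescent. arXiv:2301.01153.

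[18] G. Menon and R. L. Pego. Approach to self-similarity in Smoluchowski's coagulation equations. *Comm. Pure Appl. Math.* 57 (2004).

[19] J. R. Norris. Smoluchowski's coagulation equation: uniqueness, non-uniqueness and a hydrodynamic limit for the stochastic coalescent. *Ann. Appl. Probab.* 9 (1999).
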